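\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\eps}{\varepsilon}
\newcommand\rr{{\mathbb R}}
\newcommand\XX{\mathcal{X}}
\newcommand\WW{\mathcal{W}}
\newcommand\KK{\mathcal{K}}
\newcommand\EE{\mathcal{E}}
\newcommand\FF{\mathcal{F}}
\newcommand\BB{\mathcal{B}}
\newcommand\tn[1]{|\!|\!|#1|\!|\!|}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title[Vlasov--Maxwell with Fast Particles]
{Global Existence for the Vlasov--Maxwell System in 3D
with Particles Faster than Light}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Small solutions of the Vlasov--Maxwell system are constructed when the
particles may outrun the electromagnetic waves, as in the
nonrelativistic model or in a dielectric. The solutions exist almost
globally in general. They are global, with modified scattering, if the
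initial particle speeds avoid a thin layer around the speed of light.
\end{abstract}

\maketitle

\section{Introduction}

We study small solutions of the Vlasov--Maxwell system in three space
dimensions,
\begin{equation}\label{vm}
\begin{gathered}
\partial_tf+v\cdot\nabla_xf+\nabla_v\cdot[M(v)(E+v\wedge B)f]=0,\\
\partial_tE=\nabla_x\wedge B-j,\qquad \partial_tB=-\nabla_x\wedge E,\\
\nabla_x\cdot E=\rho,\qquad\nabla_x\cdot B=0,
\end{gathered}
\end{equation}
where $\rho=\int f\,dv$, $j=\int vf\,dv$, and $M$ is a smooth matrix
function. The waves travel with speed one, but $|v|$ may exceed one.
The choice $M=I$ gives the classical nonrelativistic system. The choice
\begin{equation}\label{diel}
M(v)=(1-|v|^2/c^2)^{1/2}(I-v\otimes v/c^2),\qquad c>1,
\end{equation}
describes relativistic particles in a uniform dielectric of refractive
index $c$, where those with $|v|>1$ emit Cherenkov radiation. We shall
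obtain a global smooth solution from small data, with particles both
slower and faster than light, provided that none of them starts very
close to the speed of light. Without this proviso, we obtain a solution
for an exponentially long time.

Two standard tools are lost in this regime. The Glassey--Strauss
representation of the field \cite{GS1} has denominators
$1+v\cdot\omega$, $|\omega|=1$, which now vanish, and the system is not
Lorentz invariant. We treat \eqref{vm} instead as a wave system with a
continuum of speeds, by the method that Sideris and Tu \cite{ST} used
for finitely many. The field equations are commuted only with
translations, rotations and scaling. Derivatives weighted by the
distance to the light cone are then recovered from the equation, as in
Klainerman and Sideris \cite{KS}. Distinct speeds interact weakly, the
resonant interaction has a null structure, and the argument closes with
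a higher energy that grows slowly and a lower one that stays bounded.
Two changes are needed. The weighted estimates are made one derivative
below the energy level, because the force on a particle must decay
almost like $t^{-2}$. Also, the lower energy measures the sources of the
field rather than $f$, whose derivatives may grow.

The relativistic system in vacuum, \eqref{diel} with $c=1$, is well
understood. Small global solutions were constructed by Glassey and
Strauss \cite{GS2}, and their assumptions were relaxed in \cite{Sc},
\cite{Bi1}, \cite{Wa}, \cite{WY}. Modified scattering is established in
\cite{Bi3}, \cite{PB}, with refinements in \cite{MPB}. Massless particles
are treated in \cite{Bi2}, and a large data theorem for one species has
recently appeared in \cite{OA}. In none of these works can a particle
travel faster than the waves.

For the nonrelativistic system, smooth solutions exist locally in time
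\cite{Wo}, \cite{As}, \cite{De}, and weak solutions exist globally
\cite{DL}. We know of no earlier global or almost global existence
theorem for smooth solutions of \eqref{vm} with particles faster than
light, apart from cases such as spherical symmetry in which the system
becomes electrostatic.

Several other ideas are borrowed. The coordinates below were used for
the Vlasov--Poisson system in \cite{FOPW}. The lifting of vector fields
to phase space is in the spirit of \cite{FJS}, \cite{Wa}. The null
structure of the Lorentz force and the role of $E+(x/t)\wedge B$ are
known from \cite{Bi1}, \cite{Bi3}, \cite{PB}. A norm below the energy
level was combined with the estimates of \cite{KS} in \cite{Hi}.

Section \ref{not} fixes the notation, section \ref{mainres} states the
theorem, and the remaining sections prove it.

\section{Notation}\label{not}

The initial time is $t=1$, and $s=1+\log t$. We work in the coordinates
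\[
y=x/t,\qquad z=tv-x,
\]
so that $v=y+z/t$ and $dx\,dv=dy\,dz$. Without a subscript, $\nabla$ and
$\triangle$ act in $y$. The unknowns, as functions of $(t,y,z)$ or
$(t,y)$, are
\begin{gather*}
g=f,\qquad Z=t^2(E+y\wedge B),\qquad b=tB,\\
\varrho=t^3\rho=\int g\,dz,\qquad J=t^3j=\int vg\,dz.
\end{gather*}

With $\sigma=1-|y|^2$, introduce the vector fields
\[
S=t\partial_t=\partial_s,\qquad\Omega=y\wedge\nabla,\qquad
X=\sigma\nabla,\qquad Q=t^{-1}\nabla.
\]
On functions of $(t,x)$, these are the scaling operator, the rotations,
$t^{-1}(t^2-|x|^2)\nabla_x$, and $\nabla_x$. Put
\[
\Gamma=(S,\Omega),\qquad V=(S,\Omega,X,Q,\nabla_z).
\]
The fields $S$, $\Omega$, $X$ are tangent to the light cone $\sigma=0$
and will be called \emph{tangential}. For a sequence of indices $\alpha$,
the corresponding product is $V^\alpha$, its length is $|\alpha|$, and
$k(\alpha)$ is the number of its tangential factors. Products $\Gamma^a$
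are defined likewise, and $\nabla^m$, $Q^n$ denote arrays of derivatives.

The commutator of two tangential fields is a combination of tangential
fields, and $[V,Q]$ is a combination of the components of $Q$. In both
cases the coefficients are polynomials in $y$. We have $[S,Q]=-Q$, and
$S$ commutes with the other fields.

Fix $R\ge1$ and let $\BB=\{|y|<R+3\}$. The size of the data will be
$\eps$. We use a second small parameter $\eta\ge\eps$, and we set
\[
\ell=1+\eta s,\qquad t_1=\exp(1/\eta).
\]
Thus $\ell\le3$ for $t\le t_1$. Constants $C$ depend only on $R$ and $M$,
and never on $\eps$, $\eta$ or $t$. For functions $h(t,y,z)$ and
$F(t,y)$, define
\begin{gather*}
|h|_m=\sum_{|\alpha|\le m}\ell^{-3k(\alpha)}|V^\alpha h|,\\
\|F\|_m=\sum_{|\alpha|\le m}\|V^\alpha F\|_{L^2(\BB)},\qquad
\tn{F}_m=\big\||F|_m\big\|_{L^2(\BB)}.
\end{gather*}
The analogue of the weighted norm of \cite{KS}, \cite{ST} is
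\[
\XX_k(F)=\sum_{m+|a|\le k}\|\sigma^m\nabla^m\Gamma^aF\|_{L^2(\BB)}.
\]
Reordering the factors by the commutation rules gives
\begin{equation}\label{equiv}
\|F\|_m\sim\sum_{k+n\le m}\XX_k(Q^nF),\qquad
\tn{F}_m\sim\sum_{k+n\le m}\ell^{-3k}\XX_k(Q^nF).
\end{equation}

Finally, let $D=S-1-y\cdot\nabla$ and $L=(D-1)D-\triangle$. If
$u(t,x)=t^{-1}F(t,x/t)$, then
\[
\partial_tu=t^{-2}DF,\qquad\square u=t^{-3}LF.
\]
The operator $L$ commutes with $\Gamma$ and $Q$. We shall use the wave
energy
\[
\WW_k(F)=\sum_{|a|\le k}\Big[\|\Gamma^aF\|_{L^2(\rr^3)}
+\|D\Gamma^aF\|_{\dot H^{-1}(\rr^3)}\Big],
\]
together with Hardy's inequality in the form
$\|F\|_{\dot H^{-1}}\le2\||y|F\|_{L^2}$.

\section{Main Result}\label{mainres}

Assume that $M$ and all of its derivatives are bounded on $\rr^3$. At
$t=1$ we prescribe $f_0\in C_0^\infty(\rr^6)$, supported in
$\{|x|\le R,\ |v|\le R\}$, and $E_0,B_0\in\bigcap_mH^m(\rr^3)$, satisfying
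the two divergence constraints in \eqref{vm}. The smallness condition is
\begin{equation}\label{small}
\begin{gathered}
|\partial^\mu f_0|\le\eps^2,\\
|\partial^\mu(E_0,B_0)|\le\eps\langle x\rangle^{-3-|\mu|}
+\eps^2\langle x\rangle^{-2-|\mu|},
\end{gathered}
\qquad|\mu|\le12,
\end{equation}
where $\langle x\rangle=(1+|x|^2)^{1/2}$. With these powers, the particle
and field energies are both $O(\eps^2)$. The last term leaves room for
the Coulomb field.

\begin{theorem}\label{thm}
There are positive constants $\eps_0$, $c_0$, $C_0$, depending only on
$R$ and $M$, such that the following hold if \eqref{small} is satisfied
with $0<\eps\le\eps_0$.

{\rm(i)} The system \eqref{vm} has a unique smooth solution for
$1\le t\le t_1=\exp(c_0/\eps)$.

{\rm(ii)} The solution is global if
\begin{equation}\label{gap}
f_0(x,v)=0\quad\mbox{whenever}\quad\big||v|-1\big|\le C_0\eps.
\end{equation}
More generally, it is global if
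\begin{equation}\label{nr}
f(t_1,x,v)=0\quad\mbox{whenever}\quad\big||v|-1\big|\le t_1^{-1/7}.
\end{equation}

On $[1,t_1]$ in case {\rm(i)}, and on $[1,\infty)$ in case {\rm(ii)},
\begin{equation}\label{decay}
|\rho|+|j|\le\frac{C\eps^2}{t^3},\qquad
|E|+|B|\le\frac{C\eps(1+\log t)^2}{(t+|x|)\langle t-|x|\rangle}.
\end{equation}
In case {\rm(ii)}, there is a continuous function $f_\infty$ such that
\begin{equation}\label{scat}
|f(t,x+tv-Y(t,v),v)-f_\infty(x,v)|\le C\eps^2t^{-1/5},\qquad t\ge t_1,
\end{equation}
where $Y(t,v)=M(v)\int_1^t\tau\,(E+v\wedge B)(\tau,\tau v)\,d\tau$.
\end{theorem}

\begin{remark}
The radius $R$ is arbitrary, so the particles may be much faster than
light. By \eqref{vel} below, velocities change by only $O(\eps)$. The
theorem therefore applies to \eqref{diel} when $R<c$, after $M$ is
modified near and beyond $|v|=c$. No sign is imposed on $f$. Several
species, each with its own $M$, are handled by summing the sources.

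We do not prove global existence for all small data. What remains open
is the effect, after time $t_1$, of the exponentially thin layer of
particles excluded by \eqref{nr}. In the proof, the obstruction is the
product $z\wedge Qb$. Our bound for $z$ grows in time, and our bound for
$Qb$ does not decay on the light cone.
\end{remark}

\section{Commutation and Null Structure}

Define the free transport operator and the rescaled force by
\[
T_0=S+z\cdot Q,\qquad K=M(v)(Z+z\wedge b).
\]
Note that $T_0v=0$.

\begin{lemma}\label{eqs}
A smooth solution of \eqref{vm}, with $f$ compactly supported, satisfies
\begin{gather}
\label{vl}T_0g+\nabla_z\cdot(Kg)=0,\\
\label{wave}LZ=G\equiv-\nabla(\sigma\varrho)+G',\qquad Lb=Q\wedge J,\\
\label{odes}S\varrho=-Q\cdot\int zg\,dz,\qquad S(tb)=-\nabla\wedge Z,
\end{gather}
where
\begin{equation}\label{gp}
G'=Q\int(y\cdot z)g\,dz+\int(z\cdot Q)(vg)\,dz-\frac1t\int Kg\,dz.
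\end{equation}
\end{lemma}

\begin{proof}
The change of variables turns $t(\partial_t+v\cdot\nabla_x)$ into $T_0$
and $\nabla_v$ into $t\nabla_z$. Also $t^2(E+v\wedge B)=Z+z\wedge b$. This
gives \eqref{vl}.

Maxwell's equations imply $\square E=-\nabla_x\rho-\partial_tj$ and
$\square B=\nabla_x\wedge j$. The latter is the equation for $b$. They
also imply
\begin{align*}
\square(tE+x\wedge B)&=t\,\square E+x\wedge\square B-2j\\
&=\nabla_x(x\cdot j-t\rho)-(t\partial_t+x\cdot\nabla_x+3)j,\\
\nabla_x\wedge(tE+x\wedge B)&=-(t\partial_t+x\cdot\nabla_x+2)B.
\end{align*}
Since $tE+x\wedge B=t^{-1}Z$, the second identity is the last equation in
\eqref{odes}, and the first reads
\[
LZ=\nabla(y\cdot J-\varrho)-SJ.
\]
Here $y\cdot J-\varrho=-\sigma\varrho+t^{-1}\int(y\cdot z)g\,dz$.
Integrating \eqref{vl} in $z$ against $1$ and $v$ gives the formula for
$S\varrho$, and
\[
SJ=-\int(z\cdot Q)(vg)\,dz+\frac1t\int Kg\,dz.\qedhere
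\]
\end{proof}

The null structure appears in the factor $\sigma$ in \eqref{wave}. Every
derivative in $G$ is one of the fields $X$ or $Q$, although $\nabla$
itself is not controlled on the light cone. At top order, we shall
instead use $z/t=v-y$ to write
\begin{equation}\label{div}
G=\sum_{|\mu|\le1}\partial_y^\mu H_\mu,\qquad H_0=-\frac1t\int Kg\,dz.
\end{equation}
For $|\mu|=1$, the components of $H_\mu$ are moments $\int p(y,v)g\,dz$
with $p$ a polynomial.

To differentiate \eqref{vl}, we replace $V$ by
\[
\hat V=\big(T_0,\ v\wedge\nabla,\ (1-|v|^2)\nabla,\ Q,\ \nabla_z-Q\big),
\]
and we count the first three entries as tangential. Set
$g_\alpha=\ell^{-3k(\alpha)}\hat V^\alpha g$ and
\[
\KK_m=\ell^{-3}|K|+\sum_{1\le|\beta|\le m}\ell^{-3k(\beta)}|V^\beta K|
+|\nabla_zK|_m.
\]

\begin{lemma}\label{comm}
Suppose that $|y|+|v|\le C$ and $|z|\le C\ell^2$ on the support of $g$.
Then $\sum_{|\alpha|\le m}|g_\alpha|\sim|g|_m$. Moreover, for
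$1\le m\le10$ and $|\alpha|\le m$, there is a function
$\lambda_\alpha(t)\ge0$ such that
\begin{equation}\label{ceq}
|(T_0+K\cdot\nabla_z+\lambda_\alpha)g_\alpha|
\le C\sum_{p=1}^m\KK_p\,|g|_{m+1-p}.
\end{equation}
\end{lemma}

\begin{proof}
The tangential entries of $\hat V-V$ are $z\cdot Q$, $z\wedge Q$ and
$-((y+v)\cdot z)Q$. The fields $V$ preserve the polynomials in
$(y,v,z,t^{-1})$ and do not raise the degree in $z$. By induction,
$\hat V^\alpha$ is therefore a sum of terms $qV^\beta$ for $|\alpha|\ge1$,
where
\[
1\le|\beta|\le|\alpha|,\qquad k(\beta)\le k(\alpha),
\]
and $q$ is such a polynomial of degree at most $k(\alpha)-k(\beta)$ in
$z$. The same holds with $V$ and $\hat V$ exchanged. On the support,
$\ell^{-3k(\alpha)}|q|\le C\ell^{-3k(\beta)}$. So the weighted sums formed
with $V$ and with $\hat V$ are equivalent there, with or without the
undifferentiated term.

We have $[T_0,\nabla]=0$, $T_0v=0$, and $[Q,T_0]=[\nabla_z,T_0]=Q$. Hence
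every field in $\hat V$ other than $Q$ commutes with $T_0$. If
$\hat V^\alpha$ contains $n$ factors $Q$, then
\[
\ell^{-3k(\alpha)}\hat V^\alpha T_0g=(T_0+\lambda_\alpha)g_\alpha,
\qquad\lambda_\alpha=n+3k(\alpha)\eta/\ell.
\]

Now apply $\ell^{-3k(\alpha)}\hat V^\alpha$ to
$K\cdot\nabla_zg+(\nabla_z\cdot K)g$. By the Leibniz rule, the terms in
which $K$ is differentiated are bounded by the right side of
\eqref{ceq}. There remains
\[
K\cdot\nabla_zg_\alpha+\ell^{-3k(\alpha)}K\cdot[\hat V^\alpha,\nabla_z]g.
\]
Only the tangential fields fail to commute with $\nabla_z$. Their
commutators with $\nabla_z$ are combinations of $Q$ with coefficients
polynomial in $v$, and $\hat V$ preserves the polynomials in
$(v,t^{-1})$. Thus $[\hat V^\alpha,\nabla_z]$ is a combination, with
bounded coefficients, of products of length at most $|\alpha|$ having at
most $k(\alpha)-1$ tangential factors. Its contribution is at most
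$C\ell^{-3}|K||g|_m$.
\end{proof}

\section{Sobolev Inequalities}

\begin{lemma}\label{sob}
For smooth $F(t,y)$, $|\alpha|\le m$, and $|y|\le R+2$,
\begin{align}
\label{sob1}|V^\alpha F|&\le C|\sigma|^{-3/2}\|F\|_{m+2},\\
\label{sob2}|V^\alpha F|&\le C\Big[\|F\|_{m+2}
+t^{1/2}\|F\|_{m+2}^{1/2}\|QF\|_{m+2}^{1/2}\Big].
\end{align}
\end{lemma}

\begin{proof}
By the commutation rules, it is enough to take $m=0$. Inequality
\eqref{sob1} is the rescaled embedding $H^2\subset L^\infty$ on a ball
centered at $y$ whose radius is a small multiple of $|\sigma(y)|$. It
implies \eqref{sob2} for $|y|\le1/2$. For $1/2\le r\le R+2$, integration
in the radial variable gives
\[
\|h(r\,\cdot)\|_{L^2(S^2)}^2\le C\|h\|_{L^2(\BB)}
\big[\|h\|_{L^2(\BB)}+\|\nabla h\|_{L^2(\BB)}\big].
\]
Apply this to $h=\Omega^aF$, $|a|\le2$, and use the Sobolev inequality on
$S^2$ and $\nabla=tQ$.
\end{proof}

\section{Weighted Decay Estimates}

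The first lemma is the estimate of \cite{KS}, lowered by one derivative
and iterated.

\begin{lemma}\label{ks}
Let $F(t,y)$ be smooth, with compact support in $y$ on compact time
intervals. Suppose that $LF=\sum_{|\mu|\le1}\partial_y^\mu H_\mu$, with
$H=(H_\mu)$ smooth and supported in $|y|\le R+2$. Then
\begin{multline}\label{kse}
\XX_k(F(t))\le C\Big[t^{-1/2}\WW_k(F(1))\\
+t^{-1/2}\int_1^t\tau^{-1/2}\XX_k(H(\tau))\,d\tau+\XX_k(H(t))\Big].
\end{multline}
\end{lemma}

\begin{proof}
Each $\Gamma^aF$ solves an equation of the same form, with $H$ replaced
by combinations of $\Gamma^{a'}H$, $|a'|\le|a|$. The energy inequality in
$L^2\times\dot H^{-1}$ for $t^{-1}(\Gamma^aF)(t,x/t)$ gives, after
rescaling,
\[
t^{1/2}\WW_k(F(t))\le C\Big[\WW_k(F(1))
+\int_1^t\tau^{-1/2}\XX_k(H(\tau))\,d\tau\Big].
\]
It remains to show that $\XX_k(F)\le C[\WW_k(F)+\XX_k(H)]$ at a fixed
time.

Since $|y|^2\triangle=(y\cdot\nabla)^2+y\cdot\nabla+\Omega^2$, the
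definition of $L$ can be rearranged as
\begin{equation}\label{id}
\sigma\triangle F=DSF-LF-\Omega^2F-(2+y\cdot\nabla)SF+2(1+y\cdot\nabla)F.
\end{equation}
Put
\[
[F]_{m,r}=\sum_{p\le m}\|\sigma^pF\|_{H^p(|y|<r)}
\sim\sum_{p\le m}\|\sigma^p\nabla^pF\|_{L^2(|y|<r)}.
\]
By \eqref{id}, the norm of $\triangle(\sigma F)$ in $H^{-1}$ of any fixed
ball is at most $C[\WW_1(F)+\|H\|_{L^2}]$. Interior elliptic regularity
gives the same bound for $[F]_{1,r}$.

For $m\ge1$, we have
\[
\triangle(\sigma^{m+1}F)=\sigma^m(\sigma\triangle F)
+2(m+1)\sigma^m\nabla\sigma\cdot\nabla F+q\,\sigma^{m-1}F
\]
with $q$ a polynomial. Insert \eqref{id} and expand
$DSF=S^2F-SF-y\cdot\nabla SF$. On any ball,
$\|\sigma^m\nabla h\|_{H^{m-1}}\le C[h]_m$ and
$\|\sigma^{m-1}h\|_{H^{m-1}}\le C[h]_{m-1}$. So elliptic regularity
yields, with $r'=r+1$,
\[
[F]_{m+1,r}\le C\Big([F]_{m,r'}+[SF]_{m,r'}
+\sum_{|a|=2}[\Gamma^aF]_{m-1,r'}+[H]_{m,r'}\Big).
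\]
Apply these bounds to $\Gamma^aF$. Induction on $m$ shows that
$[\Gamma^aF]_{m,r}\le C_r[\WW_k(F)+\XX_k(H)]$ whenever $m+|a|\le k$.
\end{proof}

From now on, $(f,E,B)$ is a smooth solution on $[1,T)$ with data as in
\eqref{small}, and we suppose that
\begin{equation}\label{a1}
g\ \mbox{is supported in}\ |y|\le R+2.
\end{equation}

Choose a smooth dyadic partition of unity $\sum_{i\ge0}\chi_i=1$ on
$[0,\infty)$, with $\chi_0$ supported in $[0,4]$ and $\chi_i$ supported in
$[2^i,2^{i+2}]$ for $i\ge1$. Define $Z_i$ by $LZ_i=\chi_i(t)LZ$, where the
Cauchy data of $t^{-1}Z_i(t,x/t)$ are $\chi_i(|x|)$ times those of
$t^{-1}Z(t,x/t)$. Define $b_i$ in the same way. By finite propagation
speed, on $\BB$ we have
\begin{equation}\label{sum}
Z=\sum Z_i,\qquad b=\sum b_i,\qquad\mbox{summed over}\quad2^i\le(R+4)t.
\end{equation}
Write $\eps_i=\eps^2+2^{-i}\eps$.

\begin{lemma}\label{dyad}
Let $G=\sum_{|\mu|\le1}\partial_y^\mu H_\mu$ be any representation with
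$H$ smooth and supported in $|y|\le R+2$. For $k+n\le10$ and
$2^i\le(R+4)t$,
\begin{align}
\label{d1}\XX_k(Q^nZ_i(t))&\le C(2^i/t)^{1/2}
\Big[\eps_i+\sup_{\tau\le t}\XX_k(Q^nH(\tau))\Big],\\
\label{d2}\XX_k(Q^nb_i(t))&\le C(2^it)^{-1/2}
\Big[\eps_i+\sup_{\tau\le t}\XX_k(Q^nJ(\tau))\Big].
\end{align}
If $k+n\le9$, then also
\begin{equation}\label{d3}
\XX_k(Q^{n+1}Z_i(t))\le C(2^it)^{-1/2}
\Big[\eps_i+\sup_{\tau\le t}\XX_k(Q^nG(\tau))\Big].
\end{equation}
\end{lemma}

\begin{proof}
Time derivatives at $t=1$ are computed from the equations. By
\eqref{small}, on the support of $\chi_i(|x|)$ the space-time derivatives
of order $m\le11$ of $tE+x\wedge B$ are $O(\eps_i2^{-i(1+m)})$ at $t=1$,
and those of $B$ are $O(\eps_i2^{-i(2+m)})$. The same bounds hold for the
pieces $t^{-1}Z_i$ and $t^{-1}b_i$, whose sources vanish near $t=1$ unless
$i=0$. With Hardy's inequality, we find for $k+n\le10$ that
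\[
\WW_k(Q^nZ_i(1))\le C\eps_i2^{i(1/2-n)},\qquad
\WW_k(Q^nb_i(1))\le C\eps_i2^{-i/2}.
\]
Now apply Lemma \ref{ks} to the equations
\begin{gather*}
LQ^nZ_i=\sum\partial_y^\mu(\chi_iQ^nH_\mu),\qquad
LQ^nb_i=Q^n\nabla\wedge(t^{-1}\chi_iJ),\\
LQ^{n+1}Z_i=\nabla(t^{-1}\chi_iQ^nG).
\end{gather*}
The sources are supported where the time is comparable to $2^i$. In
particular, the last term of \eqref{kse} is present only when
$t\sim2^i$. The three bounds follow.
\end{proof}

Sum over $i$, and use \eqref{equiv} and the fact that $\ell$ is
increasing. With $H$ as in \eqref{div}, we obtain
\begin{multline}\label{high}
\FF(t)\equiv\tn{Z(t)}_{10}+t^{1/2}\tn{b(t)}_{10}\\
\le C\Big[\eps+\sup_{\tau\le t}
\big(\tn{H(\tau)}_{10}+\tn{J(\tau)}_{10}\big)\Big].
\end{multline}

Pointwise bounds will come from the bootstrap assumption
\begin{equation}\label{a2}
\|G(t)\|_8+\|J(t)\|_8\le\eta^2,\qquad1\le t<T.
\end{equation}

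\begin{lemma}\label{ptw}
Assume \eqref{a1} and \eqref{a2}. For $|\alpha|\le5$ and $|y|\le R+2$,
\begin{align}
\label{p1}|V^\alpha Z|&\le C\eta\ell,\\
\label{p2}|V^\alpha b|+|V^\alpha QZ|
&\le C\eta\min\{1,\ t^{-1/2}|\sigma|^{-3/2}\}.
\end{align}
\end{lemma}

\begin{proof}
Use Lemma \ref{dyad} with the trivial representation $H_0=G$. It gives
\[
\|Z_i\|_8\le C(2^i/t)^{1/2}(\eps_i+\eta^2),\qquad
\|QZ_i\|_8+\|b_i\|_8\le C(2^it)^{-1/2}(\eps_i+\eta^2).
\]
By \eqref{sob2}, $|V^\alpha Z_i|\le C(\eps_i+\eta^2)$. There are $O(s)$
terms in \eqref{sum}, so
\[
|V^\alpha Z|\le C(\eps+\eta^2s)\le C\eta\ell.
\]
Summation also gives $\|b\|_8+\|QZ\|_8\le C\eta t^{-1/2}$. Then
\eqref{p2} follows from \eqref{sob1} and \eqref{sob2}.
\end{proof}

\section{Estimates for the Force}

The support of $g$ is carried by the characteristics
\[
\frac{dy}{ds}=\frac zt,\qquad\frac{dz}{ds}=K,\qquad\frac{dv}{ds}=\frac Kt,
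\]
and only characteristics in the support will be considered. In this
section we assume \eqref{a1} and \eqref{a2}, with $\eta$ small.

By Lemma \ref{ptw}, $|K|\le C\eta(\ell+|z|)$. Gronwall's inequality gives
$|z|\le C\ell^2t^{C\eta}\le Ct^{1/10}$. Consequently,
\begin{equation}\label{vel}
|v(t')-v(t)|\le C_1\eta\,t^{-9/10},\qquad t\le t'<T,
\end{equation}
for a constant $C_1\ge1$. Hence $|v|\le R+1$, and integrating $dx/dt=v$
improves \eqref{a1} to
\begin{equation}\label{a1i}
|y|\le R+1.
\end{equation}

Let $\vartheta(t)=1$ for $t\le t_1$, and $\vartheta(t)=t^{-1/4}$ for
$t>t_1$.

\begin{lemma}\label{force}
Suppose that $T\le t_1$ or that \eqref{nr} holds. Then:

{\rm(a)} On the support of $g$, we have $|z|\le C\ell^2$. If $t\ge t_1$,
we also have $|\sigma|\ge t^{-1/6}$ there.

{\rm(b)} For each $(t,y)$, the support of $g(t,y,\cdot)$ lies in a ball of
radius $C$.

{\rm(c)} On the support of $g$,
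\begin{gather}
\label{f1}\KK_5\le\kappa(t),\qquad|K|_5\le C\eta\ell^2,\\
\label{f2}\KK_{10}+|K|_{10}\le C\big[|Z|_{10}+\ell^2|b|_{10}\big],
\end{gather}
where $\kappa=C\eta(\ell^{-2}+\ell t^{-1}+\ell^2\vartheta)$ satisfies
$\int_1^\infty\kappa\,dt/t\le C$.
\end{lemma}

\begin{proof}
Let $t\ge t_1$, let $(y,z)$ be in the support, and let
$|y'-y|\le t^{-1/2}$. By \eqref{nr}, \eqref{vel}, and
$|y-v|\le Ct^{-9/10}$,
\[
|\sigma(y')|\ge\big||y'|-1\big|\ge t_1^{-1/7}-Ct_1^{-1/2}\ge t^{-1/6}.
\]
Thus \eqref{p2} gives
\begin{equation}\label{p3}
|V^\alpha b|+|V^\alpha QZ|\le C\eta\vartheta,\qquad|\alpha|\le5,
\end{equation}
at all such points $y'$. For $t\le t_1$, this bound holds throughout
$|y|\le R+2$. Along a characteristic, we now have
$|dz/ds|\le C\eta\ell+C\eta\vartheta|z|$, and
$\int\eta\vartheta\,ds\le C$. This proves (a).

For $t\le t_1$, (b) follows from (a). Let $t>t_1$, let $(y,z)$ be in the
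support, and let $|y'-y|\le C\ell^2/t$, which is less than $t^{-1/2}$.
Using \eqref{p1}, and \eqref{p3} on the segment from $y$ to $y'$, we get
\begin{equation}\label{freeze}
|K(t,y,z)-M(y')Z(t,y')|\le C\eta\big(\ell^3t^{-1}+\ell^2t^{-1/4}\big)
\le Ct^{-1/5}.
\end{equation}
Consider a characteristic with $y(t_*)=y_*$, where $t_*>t_1$. By (a),
$|y(t)-y_*|\le C\ell(t)^2/t$ for $t\le t_*$. Integrating \eqref{freeze}
with $y'=y_*$ gives
\[
\Big|z(t_*)-\int_{t_1}^{t_*}M(y_*)Z(t,y_*)\,\frac{dt}t\Big|
\le|z(t_1)|+C\le C.
\]
The integral depends only on $(t_*,y_*)$, so (b) follows.

All $V$ derivatives of $M(v)$ are bounded on the support, and those of
$z$ are $O(\ell^2)$. The Leibniz rule gives \eqref{f2} and the second
bound in \eqref{f1}. It remains to bound $\KK_5$. By \eqref{p3}, the part
$M(v)(z\wedge b)$ of $K$ contributes $O(\eta\ell^2\vartheta)$. For the
part $M(v)Z$, there are three kinds of terms.
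\begin{itemize}
\item A term carrying a factor $\ell^{-3}$ is $O(\eta\ell^{-2})$, by
\eqref{p1}.
\item A term in which $Q$ or $\nabla_z$ falls on $M(v)$ gains $t^{-1}$
and is $O(\eta\ell t^{-1})$.
\item The other terms contain a derivative of $QZ$, or $QZ$ itself, and
are $O(\eta\vartheta)$.
\end{itemize}
Finally, $\int\eta\ell^{-2}ds\le1$, the integral of $\eta\ell^2$ over
$t\le t_1$ is at most $9$, and the remaining parts of $\int\kappa\,ds$
are $O(\eta)$.
\end{proof}

\section{Energy Estimates}

\subsection*{General energy method}
We use the standard local theory. There is a unique maximal smooth
solution on an interval $[1,T_*)$, continuous in time with values in
every $H^m$, with $f$ compactly supported on compact time intervals. If
$T_*<\infty$, then the $H^{10}$ norm of $(f,E,B)$ or the support of $f$
is unbounded as $t\to T_*$. See \cite{Wo}, \cite{As}, \cite{De} for
$M=I$. The proof iterates the $H^m$ estimates for the linear transport
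and Maxwell equations, and a smooth factor $M(v)$ does not affect it.

Suppose that \eqref{a1} and \eqref{a2} hold on $[1,T)$, and that either
$T\le t_1$ or \eqref{nr} holds. We shall improve \eqref{a2}. By Lemma
\ref{force}(a), Lemma \ref{comm} applies. At $t=1$, the equations and
\eqref{small} give $|g|_{10}\le C\eps^2$.

First take $m=5$ in \eqref{ceq}. Since $\lambda_\alpha\ge0$, along each
characteristic we have
\[
\frac d{ds}\sum_{|\alpha|\le5}|g_\alpha|
\le C\kappa\sum_{|\alpha|\le5}|g_\alpha|.
\]
Because $\kappa$ is integrable,
\begin{equation}\label{gpt}
|g|_5\le C\eps^2.
\end{equation}

\subsection*{Higher energy}
Let
\[
\EE(t)=\sum_{|\alpha|\le10}\|g_\alpha(t)\|_{L^2(dy\,dz)},
\]
and let $\EE^*(t)$, $\FF^*(t)$ be the suprema of $\EE$, $\FF$ over
$[1,t]$. Take $m=10$ in \eqref{ceq}. If $p\le5$, use \eqref{f1}. If
$p\ge6$, then $11-p\le5$, and we use \eqref{f2} and \eqref{gpt}. In that
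case, integration in $z$ costs only a constant by Lemma \ref{force}(b),
and $\ell^2\le Ct^{1/2}$. The divergence of the transport field is
$\nabla_z\cdot K=O(\kappa)$. Therefore
\begin{equation}\label{en1}
\frac{d\EE}{ds}\le C\kappa\,\EE+C\eps^2\FF.
\end{equation}

The fields $S$, $\Omega$, $X$, $Q$ commute with integration in $z$. By
Lemma \ref{force}(b) and the Cauchy--Schwarz inequality,
\begin{equation}\label{mom}
\tn{\textstyle\int p(y,v)g\,dz}_{10}\le C\EE
\end{equation}
for each polynomial $p$. Likewise, since
$|Kg|_{10}\le C[|K|_5|g|_{10}+|K|_{10}|g|_5]$,
\begin{equation}\label{h0}
\tn{H_0}_{10}\le Ct^{-1}\big[\eta\ell^2\EE+\eps^2\FF\big].
\end{equation}
Inserting these bounds in \eqref{high} gives
$\FF^*\le C[\eps+\EE^*+\eps^2\FF^*]$, and hence
$\FF^*\le C[\eps+\EE^*]$. Then \eqref{en1} implies
\[
\eps^2+\EE^*(t)\le C\eps^2
+C\int_1^t(\kappa+\eps)(\eps^2+\EE^*)\,\frac{d\tau}\tau.
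\]
By Gronwall's inequality,
\begin{equation}\label{en2}
\EE(t)\le C\eps^2t^{C\eps},\qquad\FF(t)\le C\eps\,t^{C\eps}.
\end{equation}

\subsection*{Lower energy}
Since $\nabla(\sigma\varrho)=X\varrho-2y\varrho$, we have
\begin{equation}\label{low}
\|G\|_8+\|J\|_8\le C\big[\|\varrho\|_9+\|G'\|_8+\|J-y\varrho\|_8\big].
\end{equation}
Removing the weights in $\tn{\cdot}_{10}$ costs a factor $\ell^{30}$, and
$|z|\le C\ell^2$. So the argument for \eqref{mom}, together with
\eqref{h0} and \eqref{en2}, gives
\begin{equation}\label{unw}
\|\varrho\|_{10}+\Big\|\int z\,p(y,v)g\,dz\Big\|_{10}+t\|H_0\|_{10}
\le C\eps^2\ell^{32}t^{C\eps}.
\end{equation}

\subsubsection*{Before time $t_1$}
Here $\ell\le3$ and $t^{C\eps}\le C$, because $\eps\le\eta$. By
\eqref{gp}, \eqref{unw}, and $J-y\varrho=t^{-1}\int zg\,dz$, the right
side of \eqref{low} is at most $C\eps^2$.

\subsubsection*{After time $t_1$}
Now the particles have left the light cone. On their support,
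$Q=(t\sigma)^{-1}X$ and $|t\sigma|\ge t^{5/6}$. Let $h(t,y)$ be a moment
of $g$. Commuting $Q$ to the left, we get
\[
\|Qh\|_9\le Ct^{-5/6}\|h\|_{10}.
\]
It follows from \eqref{odes}, \eqref{gp} and \eqref{unw} that
\[
\|S\varrho\|_9+\|G'\|_8+\|J-y\varrho\|_8
\le C\eps^2\ell^{32}t^{-5/6+C\eps}\le C\eps^2t^{-3/4}.
\]
If $V^\alpha$ has $n$ factors $Q$, then
$SV^\alpha=V^\alpha S-nV^\alpha$. Hence
$\frac d{ds}\|\varrho\|_9\le\|S\varrho\|_9$. Integrating from $t_1$ shows
that $\|\varrho\|_9\le C\eps^2$.

In both cases, we have proved that
\begin{equation}\label{impr}
\|G\|_8+\|J\|_8\le C_2^2\eps^2.
\end{equation}
The constant $C_2\ge1$ is independent of $\eta$, and we take it large
enough that \eqref{impr} holds at $t=1$.

\subsection*{Conclusion of the proof}
Choose $\eta=2C_2\eps$, so that $c_0=1/(2C_2)$. Then \eqref{a1i} and
\eqref{impr} are strict improvements of \eqref{a1} and \eqref{a2}. By
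continuity, all of the estimates hold for $t<\min\{T_*,t_1\}$, and they
hold for all $t<T_*$ if \eqref{nr} is satisfied.

In the original variables, the derivatives of $f$ are
$\nabla_x=Q-\nabla_z$ and $\nabla_v=t\nabla_z$. So \eqref{en2} bounds $f$,
and hence $j$, in $H^{10}$ on bounded time intervals. The energy
inequality for Maxwell's equations does the same for $(E,B)$. The support
of $f$ is controlled by \eqref{vel}. Thus $T_*>t_1$, and $T_*=\infty$
under \eqref{nr}.

Let $C_0=4C_1C_2$. If \eqref{gap} holds, then by \eqref{vel} the support
of $f(t_1)$ lies in $||v|-1|\ge C_1\eta$. Since $C_1\eta>t_1^{-1/7}$ for
small $\eps$, this gives \eqref{nr}. The existence statements are proved.

The first bound in \eqref{decay} follows from \eqref{gpt} and Lemma
\ref{force}(b). For $|y|\le R+2$, Lemma \ref{ptw} gives
$|\nabla Z|\le C\eps\min\{t,s/|\sigma|\}$. Integration of the second
equation in \eqref{odes} then gives
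\[
|tb|\le C\eps\min\{t,s^2/|\sigma|\}.
\]
Since $t|\sigma|\ge|t-|x||$ and $E=t^{-2}Z-y\wedge B$, this is the field
bound in \eqref{decay}. If $|x|\ge(R+2)t$, then the backward light cone
from $(t,x)$ meets no particles, and Kirchhoff's formula gives
$|E|+|B|\le C\eps|x|^{-2}$.

Finally, let $h(t,\xi,v)=f(t,\xi+tv-Y(t,v),v)$. This is $g$ evaluated at
$z=Y-\xi$, $y=v-z/t$. Since $SY=M(v)Z(t,v)$, equation \eqref{vl} gives
\[
Sh=\big[M(v)Z(t,v)-K\big]\cdot\nabla_zg-M(v)Z(t,v)\cdot Qg
-(\nabla_z\cdot K)g.
\]
Let $t>t_1$. On the support, the bracket is $O(t^{-1/5})$ by
\eqref{freeze} with $y'=v$. Also $|\nabla_z\cdot K|\le Ct^{-1/4}$ by
\eqref{p1} and \eqref{p3}, and
$|Qg|\le t^{-5/6}|Xg|\le C\eps^2\ell^3t^{-5/6}$. With \eqref{gpt}, this
yields $|Sh|\le C\eps^2t^{-1/5}$. Integration in $s$ proves \eqref{scat}
and finishes the proof of Theorem \ref{thm}.

\begin{thebibliography}{99}

\bibitem{As} K. Asano, \emph{On local solutions of the initial value
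problem for the Vlasov--Maxwell equation}, Comm. Math. Phys. \textbf{106}
(1986), 551--568.

\bibitem{Bi1} L. Bigorgne, \emph{Sharp asymptotic behavior of solutions of
the 3d Vlasov--Maxwell system with small data}, Comm. Math. Phys.
\textbf{376} (2020), 893--992.

\bibitem{Bi2} L. Bigorgne, \emph{Sharp asymptotics for the solutions of
the three-dimensional massless Vlasov--Maxwell system with small data},
Ann. Henri Poincar\'e \textbf{22} (2021), 219--273.

\bibitem{Bi3} L. Bigorgne, \emph{Global existence and modified scattering
for the solutions to the Vlasov--Maxwell system with a small distribution
function}, Anal. PDE \textbf{18} (2025).

\bibitem{De} P. Degond, \emph{Local existence of solutions of the
Vlasov--Maxwell equations and convergence to the Vlasov--Poisson equations
for infinite light velocity}, Math. Methods Appl. Sci. \textbf{8} (1986),
533--558.

\bibitem{DL} R. DiPerna and P.-L. Lions, \emph{Global weak solutions of
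Vlasov--Maxwell systems}, Comm. Pure Appl. Math. \textbf{42} (1989),
729--757.

\bibitem{FJS} D. Fajman, J. Joudioux, and J. Smulevici, \emph{A vector
field method for relativistic transport equations with applications},
Anal. PDE \textbf{10} (2017), 1539--1612.

\bibitem{FOPW} P. Flynn, Z. Ouyang, B. Pausader, and K. Widmayer,
\emph{Scattering map for the Vlasov--Poisson system}, Peking Math. J.
\textbf{6} (2023), 365--392.

\bibitem{GS1} R. Glassey and W. Strauss, \emph{Singularity formation in a
collisionless plasma could occur only at high velocities}, Arch. Rational
Mech. Anal. \textbf{92} (1986), 59--90.

\bibitem{GS2} R. Glassey and W. Strauss, \emph{Absence of shocks in an
initially dilute collisionless plasma}, Comm. Math. Phys. \textbf{113}
(1987), 191--208.

\bibitem{Hi} K. Hidano, \emph{The global existence theorem for
quasi-linear wave equations with multiple speeds, II}, arXiv:1310.6523.

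\bibitem{KS} S. Klainerman and T. C. Sideris, \emph{On almost global
existence for nonrelativistic wave equations in 3D}, Comm. Pure Appl.
Math. \textbf{49} (1996), 307--321.

\bibitem{MPB} G. Mattingly, S. Pankavich, and J. Ben-Artzi, \emph{Sharp
time decay and scattering of small data solutions to the relativistic
Vlasov--Maxwell system}, arXiv:2609.29013.

\bibitem{OA} OpenAI, \emph{Global classical solutions of the
three-dimensional relativistic Vlasov--Maxwell system}, preprint (2026),
github.com/openai/math.

\bibitem{PB} S. Pankavich and J. Ben-Artzi, \emph{Modified scattering of
solutions to the relativistic Vlasov--Maxwell system inside the light
cone}, preprint (2023).

\bibitem{Sc} J. Schaeffer, \emph{A small data theorem for collisionless
plasma that includes high velocity particles}, Indiana Univ. Math. J.
\textbf{53} (2004), 1--34.

\bibitem{ST} T. C. Sideris and S.-Y. Tu, \emph{Global existence for
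systems of nonlinear wave equations in 3D with multiple speeds}, SIAM J.
Math. Anal. \textbf{33} (2001), 477--488.

\bibitem{Wa} X. Wang, \emph{Propagation of regularity and long time
behavior of the 3D massive relativistic transport equation II:
Vlasov--Maxwell system}, Comm. Math. Phys. \textbf{389} (2022), 715--812.

\bibitem{WY} D. Wei and S. Yang, \emph{On the 3D relativistic
Vlasov--Maxwell system with large Maxwell field}, Comm. Math. Phys.
\textbf{383} (2021), 2275--2307.

\bibitem{Wo} S. Wollman, \emph{An existence and uniqueness theorem for the
Vlasov--Maxwell system}, Comm. Pure Appl. Math. \textbf{37} (1984),
457--462.

\end{thebibliography}

\end{document}
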